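\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.00in]{geometry}
\usepackage{microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{heuristic*}{Heuristic}

\numberwithin{equation}{section}

\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bigc}{Big}
\DeclareMathOperator{\GL}{GL}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}

\title[Numerical dimensions fill intervals]{Numerical dimensions on Calabi--Yau manifolds fill intervals}
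\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The numerical dimension of a pseudoeffective \(\R\)-divisor \(D\) records the growth of \(h^0(X,\floor{mD}+A)\). Lesieutre found an eigenclass of a pseudoautomorphism with growth \(m^{3/2}\), and asked whether the exponents arising in this way are always rational. We show that they can be transcendental, already on a Calabi--Yau threefold, and that every real number \(\kappa \geq 6/5\) is the numerical dimension of an \(\R\)-divisor on some Calabi--Yau manifold. The reason is a general dichotomy: a suitably large group of pseudoautomorphisms either virtually preserves a bilinear form on \(N^1(X)\), or produces a whole interval of numerical dimensions, determined by its dynamical degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let \(D\) be a pseudoeffective \(\R\)-divisor on a smooth projective variety \(X\) of dimension \(n\), and let \(A\) be sufficiently ample. Following Nakayama~\cite{nakayama}, one measures the positivity of the class of \(D\) by the rate at which \(h^0(X,\floor{mD}+A)\) grows with \(m\). For nef \(D\) the rate is an integer power of \(m\). Lesieutre~\cite{lesieutre} discovered that this fails in general: on a Calabi--Yau threefold studied by Oguiso~\cite{oguiso}, there is a class for which the rate is \(m^{3/2}\).

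His exponent comes from dynamics. Suppose that \(\phi\) is a pseudoautomorphism with first dynamical degree \(\lambda_1(\phi) > 1\), and that leading eigenclasses \(\Delta_+\) and \(\Delta_-\) of \(\phi\) and \(\phi^{-1}\) have ample sum. The exponent attached to \(\Delta_+\) is then
\begin{equation}
\label{kappaphi}
\kappa(\phi) = n \cdot \frac{\log \lambda_1(\phi^{-1})}{\log \lambda_1(\phi) + \log \lambda_1(\phi^{-1})}.
\end{equation}
Lesieutre raised the question of whether this number must be rational.

Subsequent computations on Calabi--Yau varieties were consistent with a positive answer. In Picard rank two the exponent is \(n/2\), by work of Hoff--Stenger~\cite{hoffstenger} and Jiang--Wang~\cite{jiangwang}. Filip, Lesieutre and Tosatti~\cite{flt} treated every boundary class on the Wehler manifolds. They found that \(\log h^0(X,\floor{mD}+A)/\log m\) may oscillate, but that its lower limit always lies in \(\frac12\Z\). In these examples the pseudoautomorphisms preserve a quadratic form on \(N^1(X)\), which forces \(\lambda_1(\phi) = \lambda_1(\phi^{-1})\).

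We show that without such a form the picture is quite different. Write \(\asymp\) for equality up to a bounded factor.

\begin{theorem}
\label{threefold}
There is a smooth Calabi--Yau threefold \(X\) with the following properties.
\begin{enumerate}
\item It has a pseudoautomorphism \(\phi\) for which \(\Delta_+ + \Delta_-\) is ample and \(\kappa(\phi) \approx 1.159\) is transcendental. If \(D\) represents \(\Delta_+\) and \(A\) is sufficiently ample, then \(h^0(X,\floor{mD}+A) \asymp m^{\kappa(\phi)}\) as \(m \to \infty\).
\item Let \(f\) be a positive differentiable function with \(6/5 \leq m f'(m)/f(m) \leq 9/5\) for all large \(m\). Then there is a pseudoeffective \(\R\)-divisor \(D\) on \(X\) such that, for \(A\) sufficiently ample,
\[
h^0(X,\floor{mD}+A) \asymp f(m) \qquad (m \to \infty).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{everyreal}
For every real number \(\kappa \geq 6/5\), there is a pseudoeffective \(\R\)-divisor \(D\) on a Calabi--Yau manifold \(X\) with \(h^0(X,\floor{mD}+A) \asymp m^\kappa\) for \(A\) sufficiently ample.
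\end{theorem}

Both results rest on a statement about arbitrary varieties. Let \(\Gamma\) be a group of pseudoautomorphisms of \(X\), and let \(J(\Gamma)\) be the closure of the set of numbers \eqref{kappaphi}, as \(\phi\) ranges over all elements of \(\Gamma\) with \(\lambda_1(\phi) > 1\). Call \(\phi\) \emph{admissible} if \(\phi\) and \(\phi^{-1}\) each have a simple dominant eigenvalue on \(N^1(X)\) and \(\Delta_+ + \Delta_-\) is big.

\begin{theorem}
\label{general}
Suppose that \(X\) is a smooth projective variety of dimension \(n\), and that \(\Gamma\) acts strongly irreducibly on \(N^1(X)\) and contains an admissible element. Then \(J(\Gamma)\) is a closed interval centered at \(n/2\), and the following hold.
\begin{enumerate}
\item Every \(\kappa \in J(\Gamma)\) equals \(\lim_{m} \log h^0(X,\floor{mD}+A)/\log m\) for some pseudoeffective \(\R\)-divisor \(D\) and all sufficiently ample \(A\).
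\item If \(f\) is a positive differentiable function and \(m f'(m)/f(m)\) stays in a compact subset of the interior of \(J(\Gamma)\) for large \(m\), then some pseudoeffective \(\R\)-divisor \(D\) satisfies
\[
h^0(X,\floor{mD}+A) \asymp \vol(mD+A) \asymp f(m)
\]
for \(A\) sufficiently ample.
\item \(J(\Gamma) = \{n/2\}\) if and only if a subgroup of finite index in \(\Gamma\) preserves a nonzero bilinear form on \(N^1(X)\). Otherwise, the transcendental values \(\kappa(\phi)\) with \(\phi \in \Gamma\) admissible are dense in \(J(\Gamma)\).
\end{enumerate}
\end{theorem}

On the threefold of Theorem~\ref{threefold} we also prove a converse to (1): the limits which occur are exactly \(0\), \(2\), \(3\) and the points of \(J(\Gamma)\).

The device of moving \(mD+A\) into a fixed cone by a pseudoautomorphism is Lesieutre's, and its use along an arbitrary infinite word in the group appears in~\cite{flt}. We replace the hyperbolic geometry used there by the semigroups of proximal maps of Abels--Margulis--Soifer~\cite{ams} and Benoist~\cite{benoist}. In particular, the fact that \(J(\Gamma)\) is an interval reflects Benoist's theorem on limit cones. The method needs the group as an input. We do not prove that a Calabi--Yau manifold with irrational boundary classes has enough pseudoautomorphisms, as the Kawamata--Morrison cone conjecture predicts, and so we do not determine numerical dimensions on every Calabi--Yau manifold.

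\section{Preliminaries}

We work over \(\C\), and \(X\) is always smooth and projective of dimension \(n\). It is \emph{Calabi--Yau} if \(K_X \sim 0\) and \(H^q(X,\cO_X) = 0\) for \(0 < q < n\). Fix a very ample divisor \(H\) and a Euclidean norm on the real vector space \(N^1(X)\). Write \(\alpha \leq \beta\) when \(\beta - \alpha\) is pseudoeffective. For classes depending on a parameter, \(\alpha \asymp \beta\) means that \(C^{-1}\alpha \leq \beta \leq C\alpha\) with \(C\) independent of the parameter. The letters \(c\) and \(C\) denote positive constants which may change from line to line. Since the pseudoeffective cone is closed, convex and contains no line, \(-\beta \leq \alpha \leq \beta\) implies \(\abs{\alpha} \leq C\abs{\beta}\).

\begin{definition}
A pseudoeffective \(\R\)-divisor \(D\) has \emph{growth exponent} \(\kappa\) if, for every sufficiently ample Cartier divisor \(A\),
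\[
\lim_{m \to \infty} \frac{\log h^0(X,\floor{mD}+A)}{\log m} = \kappa.
\]
\end{definition}

When the growth exponent exists, it equals the numerical dimension \(\kappa_\sigma^\R(D)\), the supremum of those \(k\) for which \(\limsup h^0(X,\floor{mD}+A)/m^k > 0\); see \cite{lesieutre,choipark}. How ample \(A\) must be is allowed to depend on \(D\). The divisors \(mD - \floor{mD}\) are effective and have bounded classes, so we can and do assume that
\begin{equation}
\label{rounding}
\tfrac12(mD+A) \leq \floor{mD}+A \leq mD+A \quad \text{for all } m \geq 1.
\end{equation}

The following standard lemma turns inequalities of classes into bounds on sections.

\begin{lemma}
\label{sections}
There is a Cartier divisor \(B_0\) such that \(h^0(X,L) \geq h^0(X,L')\) whenever \(L\) and \(L'\) are Cartier and \(L \geq L' + B_0\). Consequently, for \(L\) Cartier and \(t\) larger than a constant,
\[
L \geq tH \implies h^0(X,L) \geq c\,t^n, \qquad L \leq tH \implies h^0(X,L) \leq C\,t^n.
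\]
\end{lemma}

\begin{proof}
Take \(B_0 = K_X + (n+2)H\). If \(B\) is a pseudoeffective Cartier divisor, then the nonzero sheaf \(\cO_X(B_0+B) \otimes \mathcal J(\norm{B+H})\) is globally generated~\cite[Corollary 11.2.13]{lazarsfeld}. Hence \(L - L'\) has a nonzero section, which gives the first claim. For the second, choose an integer \(e\) with \(eH \geq B_0\), and compare \(L\) with \((\floor{t}-e)H\) or with \((\lceil t \rceil + e)H\).
\end{proof}

A pseudoautomorphism is a birational self-map which is an isomorphism in codimension one. Pulling back by such a map preserves \(h^0\), the volume, the order \(\leq\) and the lattice of integral classes. From now on we identify \(\Gamma\) with the group of pullback maps \(g = \phi^\ast \in \GL(N^1(X))\). Its elements have determinant \(\pm1\), and only finitely many have norm below a given bound. If \(\beta\) is big, then \(\{\alpha : -\beta \leq \alpha \leq \beta\}\) contains a ball about the origin, and so
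\begin{equation}
\label{normbig}
\norm{g} \asymp \abs{g\beta}
\end{equation}
uniformly for \(g \in \Gamma\) and for \(\beta\) in a compact subset of \(\Bigc(X)\).

Let \(\lambda(g) = \lambda_1(\phi)\) be the spectral radius of \(g\), and put \(\mu(g) = \lambda(g^{-1})\). If one of these exceeds \(1\), then so does the other, and \eqref{kappaphi} reads
\[
\kappa(g) = n \cdot \frac{\log \mu(g)}{\log (\lambda(g)\mu(g))}.
\]
Note that \(\kappa(g^{-1}) = n - \kappa(g)\).

\begin{remark}
The quantity displayed in~\cite{lesieutre} is \(n - \kappa(g)\), the order of vanishing of \(\vol(\Delta_+ + tA)\) at \(t = 0\). This makes no difference to the question of rationality.
\end{remark}

\begin{definition}
An element \(g \in \Gamma\) is \emph{proximal} if \(\lambda(g)\) is a simple root of its characteristic polynomial and all other roots have smaller modulus. It is \emph{admissible} if \(\lambda(g) > 1\), both \(g\) and \(g^{-1}\) are proximal, and their leading eigenvectors \(\Delta_+\) and \(\Delta_-\) can be chosen so that \(\Delta_+ + \Delta_-\) is big. The group \(\Gamma\) is \emph{strongly irreducible} if each of its subgroups of finite index acts irreducibly on \(N^1(X)\).
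\end{definition}

For admissible \(g\), the class \(\Delta_+ = \lim \lambda(g)^{-k} g^k(\Delta_+ + \Delta_-)\) is pseudoeffective, and likewise \(\Delta_-\).

Transcendence will come from two results. The first is the Gelfond--Schneider theorem, according to which a ratio of logarithms of real algebraic numbers greater than \(1\) is either rational or transcendental. Thus \(\kappa(g)\) is transcendental as soon as it is irrational. The second is needed only for part (3) of Theorem~\ref{general}.

\begin{theorem}[{Prasad--Rapinchuk \cite[Theorem 2]{pr}}]
\label{prasadrapinchuk}
Let \(G\) be a connected semisimple real algebraic group. Every Zariski dense subsemigroup of \(G(\R)\) contains an element which generates a Zariski dense subgroup of a maximal torus of \(G\).
\end{theorem}

\section{Main example}

\begin{example}
Fix \(n \geq 3\), and write a point of \((\P^2)^n\) as \((p_i)\), with \(i \in \Z/n\). For each \(i\), let \(q_i(p_i;p_{i+1})\) be a general form of degree \(2\) in \(p_i\) and degree \(1\) in \(p_{i+1}\). Set
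\[
X = X_n = \{q_1 = \cdots = q_n = 0\} \subset (\P^2)^n,
\]
and let \(H_i\) be the pullback of the hyperplane class from the \(i\)th factor.

When all of the other coordinates are fixed, \(p_i\) is constrained to lie on the line \(q_{i-1} = 0\) and on the conic \(q_i = 0\). Exchanging the two points of intersection defines a birational involution \(\tau_i\) of \(X\). Involutions of this sort on complete intersections are familiar from \cite{oguiso,cantatoguiso,yanez,bclr}. What matters here is that each factor is tied to its two neighbors in different ways.
\end{example}

\begin{lemma}
\label{geometry}
The variety \(X\) is a Calabi--Yau manifold of dimension \(n\), and \(H_1,\ldots,H_n\) is a basis of \(N^1(X)\). The \(\tau_i\) are pseudoautomorphisms, and
\[
\tau_i^\ast H_i = -H_i + H_{i+1} + 4H_{i-1}, \qquad \tau_i^\ast H_j = H_j \quad (j \neq i).
\]
\end{lemma}

\begin{proof}
By Bertini's theorem and adjunction, \(X\) is smooth of dimension \(n\) with \(K_X \sim 0\). In the Koszul resolution of \(\cO_X\), the summand indexed by \(I \subset \Z/n\) is \(\cO(-\sum_{i \in I}(2H_i + H_{i+1}))\). Unless \(I\) is empty or everything, there is some \(i \in I\) with \(i-1 \notin I\). The summand then has degree \(-2\) on the \(i\)th factor, and so it has no cohomology. It follows that \(h^0(X,\cO_X) = 1\) and \(H^q(X,\cO_X) = 0\) for \(0<q<n\).

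The class \([X] = \prod_j (2H_j + H_{j+1})\) contains the monomial \(H_{i-1}\prod_{j \neq i} H_j\) with positive coefficient, so \(H_i^2H_{i+1}\) is numerically nonzero on \(X\). The nef divisors \(H_i\) and \(2H_i + H_{i+1}\) therefore have numerical dimensions at least \(2\) and \(3\). By Kawamata--Viehweg vanishing,
\[
H^q(X,-H_i) = 0 \quad (q \leq 1), \qquad H^q(X,-2H_i - H_{i+1}) = 0 \quad (q \leq 2).
\]
The first vanishing and the Euler sequences show that the \(H_i\) give a basis of \(H^1(X,\Omega^1_{(\P^2)^n}\vert_X)\). The second and the conormal sequence identify this space with \(H^1(X,\Omega^1_X)\). Hence the \(H_i\) form a basis of \(N^1(X)\).

Let \(Y \subset (\P^2)^{n-1}\) be cut out by the \(q_j\) with \(j \neq i-1,i\), and let \(\pi : X \to Y\) forget \(p_i\). As a linear form in \(p_i\), the form \(q_{i-1}\) has a coefficient vector \(l(p_{i-1})\) consisting of three general conics, which have no common zero. So \(q_{i-1}\) defines a \(\P^1\)-bundle over \(Y\), in which \(X\) is a divisor of degree two on the fibers. The fibers contained in \(X\) lie over the zeros of a section of a rank three bundle, and as \(q_i\) varies these sections generate the bundle. For general \(q_i\), such fibers thus lie over a set of codimension at least three in \(Y\). Consequently \(\pi\) is finite of degree two outside a set of codimension at least two in \(X\).

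Because \(K_X \sim 0\), the covering involution \(\tau_i\) is a pseudoautomorphism. It fixes \(H_j\) for \(j \neq i\), and \(H_i + \tau_i^\ast H_i = \pi^\ast\pi_\ast H_i\). For a general linear form \(h\) in \(p_i\), the pushforward of \(\{h = 0\}\) is defined by the resultant \(q_i(h \times l(p_{i-1});p_{i+1})\), where \(\times\) is the cross product. This has degree \(4\) in \(p_{i-1}\) and degree \(1\) in \(p_{i+1}\).
\end{proof}

Write \(x_i(\beta)\) for the coefficient of \(H_i\) in a class \(\beta\). According to the lemma, \(R_i = \tau_i^\ast\) is the reflection
\[
R_i\beta = \beta - x_i(\beta)\,\alpha_i, \qquad \alpha_i = 2H_i - H_{i+1} - 4H_{i-1}.
\]
Let \(\Gamma_n\) be the group generated by the \(R_i\), and let \(\phi = \tau_n \circ \cdots \circ \tau_1\). For instance, when \(n = 3\),
\[
\phi^\ast = R_1R_2R_3 = \begin{pmatrix} -1 & -4 & -17 \\ 1 & 3 & 13 \\ 4 & 17 & 71 \end{pmatrix}, \qquad \lambda_1(\phi) \approx 73.14, \quad \lambda_1(\phi^{-1}) \approx 14.90.
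\]

\begin{theorem}
\label{computation}
Put \(\kappa_n = \kappa(\phi)\).
\begin{enumerate}
\item The group \(\Gamma_n\) is strongly irreducible, and \(\phi^\ast\) is admissible, with \(\Delta_+ + \Delta_-\) ample.
\item We have \(\kappa_3 < 6/5\), and \(\kappa_n < n/3\) for \(n \geq 4\). The number \(\kappa_3\) is transcendental.
\item The growth exponents which occur on \(X_3\) are exactly the elements of \(\{0,2,3\} \cup J(\Gamma_3)\).
\end{enumerate}
\end{theorem}

The first two parts are linear algebra, and we settle them now. The third is proved after Theorem~\ref{general}.

\begin{proof}[Proof of Theorem~\ref{computation}, (1)]
The \(\alpha_i\) form a basis of \(N^1(X)\), since their circulant matrix has the nonzero eigenvalues \(2 - \omega - 4\omega^{-1}\), where \(\omega^n = 1\). A nonzero invariant subspace contains a vector with some \(x_i \neq 0\), and so it contains \(\alpha_i\). As \(x_{i+1}(\alpha_i) \neq 0\), it then contains every \(\alpha_j\). Thus \(\Gamma_n\) is irreducible.

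To prove strong irreducibility it is enough to treat a normal subgroup \(\Gamma'\) of finite index. Let \(W\) be a minimal nonzero \(\Gamma'\)-invariant subspace. If \(\dim W \geq 2\), then \(W \cap R_iW\) contains the nonzero subspace \(W \cap \{x_i = 0\}\). By minimality \(R_iW = W\) for all \(i\), and \(W = N^1(X)\). If \(\dim W = 1\), then the \(\Gamma_n\)-translates of \(W\) are \(\Gamma'\)-invariant lines spanning \(N^1(X)\), so that \(\Gamma'\) is diagonalizable. However, \(R_1R_2\) acts on the span of \(\alpha_1,\alpha_2\) by \(\left(\begin{smallmatrix} 3 & -4 \\ 1 & -1 \end{smallmatrix}\right)\) and trivially on the quotient. It is a nontrivial unipotent, and a power of it lies in \(\Gamma'\), a contradiction.

Let \(\sigma\) be the linear map with \(\sigma H_i = H_{i+1}\), and put \(T = R_1\sigma\). From \(R_{i+1} = \sigma R_i\sigma^{-1}\) and \(\sigma^n = 1\) we get \(\phi^\ast = T^n\). Now \(TH_j = H_{j+1}\) for \(1 \leq j < n\), while \(TH_n = -H_1 + H_2 + 4H_n\). So \(T\) is the companion matrix of
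\[
F(z) = z^n - 4z^{n-1} - z + 1.
\]
Since \(F(4) < 0\), there is a real root \(r > 4\). Rouch\'e's theorem, applied with the term \(4z^{n-1}\), puts the other \(n-1\) roots in \(\abs{z} < 2\). On the unit disc, \(F(z) = (1-z)(1-\Phi(z))\), where
\[
\Phi(z) = z^{n-1}(4 + 3z + 3z^2 + \cdots).
\]
Let \(s \in (0,1)\) solve \(\Phi(s) = 1\). Because the coefficients are positive, \(s\) is a simple root of \(F\), and it is the only root with \(\abs{z} \leq s\). Therefore \(\phi^\ast\) and its inverse are proximal, with \(\lambda = r^n\) and \(\mu = s^{-n}\).

For a root \(\zeta\) of \(F\), an eigenvector of \(T\) is
\[
e_\zeta = -\zeta^{-1}H_1 + (\zeta-1)\sum_{j=2}^{n-1}\zeta^{-j}H_j + H_n.
\]
Take \(\Delta_+ = 2e_r\) and \(\Delta_- = -e_s\). Every coefficient of \(\Delta_+ + \Delta_-\) is positive, so this class is ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{computation}, (2)]
We have \(\kappa_n = n\log(1/s)/\log(r/s)\). If \(n \geq 4\), then \(F(1/2) > 0\), so that \(s > 1/2\) and \(rs^2 > 1\). This says that \(\kappa_n < n/3\). If \(n = 3\), then \(F(2/5) > 0\), so that \(r^2s^3 > 16 \cdot 8/125 > 1\). This says that \(\kappa_3 < 6/5\). Numerically, \(r \approx 4.1819\), \(s \approx 0.4064\) and \(\kappa_3 \approx 1.159\).

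Suppose that \(\kappa_3\) is rational. Then \(r^ps^q = 1\) for some positive integers \(p\) and \(q\), and \(q > p\) because \(rs > 1\). The cubic \(F\) is irreducible over \(\Q\), as \(F(\pm1) \neq 0\). A Galois automorphism sending \(s\) to \(r\) sends \(r\) to a root \(\zeta\), and \(\abs{\zeta} \geq s\). This gives \(1 = \abs{\zeta}^pr^q \geq (rs)^pr^{q-p} > 1\), which is absurd. So \(\kappa_3\) is irrational, and hence transcendental.
\end{proof}

\begin{heuristic*}
Here is the idea behind Theorem~\ref{general}; the proof follows. Take an infinite word \(g_1g_2\cdots\) in elements of \(\Gamma\), each of which attracts towards a point near \(\Delta_+\) and repels from a point near \(\Delta_-\). Put \(w_k = g_1 \cdots g_k\), and let \(D\) be the limiting direction of \(w_k\Delta_+\). Then \(w_k^{-1}\) shrinks \(D\) by a factor of roughly \(a_k = \norm{w_k}\) and stretches \(\Delta_-\) by a factor of roughly \(b_k = \norm{w_k^{-1}}\). For \(m = a_kb_k\), it follows that
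\[
w_k^{-1}(mD + \Delta_-) \approx b_k(\Delta_+ + \Delta_-),
\]
and the right side has about \(b_k^n\) sections. If the letters at our disposal have different values of \(\kappa\), then by mixing them we can steer \(b_k^n\) along a prescribed function of \(a_kb_k\).
\end{heuristic*}

For the next three lemmas, \(X\) is any smooth projective variety and \(\Gamma\) satisfies the hypotheses of Theorem~\ref{general}. Fix an admissible \(g_0 \in \Gamma\), with eigenvectors \(\Delta_\pm\). Define linear forms \(\ell_\pm\) by
\[
\lim_{k \to \infty} \lambda(g_0)^{-k}g_0^kv = \ell_+(v)\Delta_+, \qquad \lim_{k \to \infty}\mu(g_0)^{-k}g_0^{-k}v = \ell_-(v)\Delta_-.
\]
They are nonnegative on pseudoeffective classes, and \(\ell_\pm(\Delta_\pm) = 1\). Consider the closed convex cones
\[
U^\pm_\epsilon = \{v : \abs{v - \ell_\pm(v)\Delta_\pm} \leq \epsilon\,\ell_\pm(v)\}.
\]
Choose \(\epsilon > 0\) so that the closed ball of radius \(2\epsilon\) about \(\Delta_+ + \Delta_-\) consists of big classes. Then
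\begin{equation}
\label{bigsum}
u^+ + u^- \asymp H \quad \text{for all } u^\pm \in U^\pm_\epsilon \text{ with } \ell_\pm(u^\pm) = 1.
\end{equation}
For \(g \in \Gamma\), set \(a(g) = \ell_+(g\Delta_+)\) and \(b(g) = \ell_-(g^{-1}\Delta_-)\), and define
\[
\Sigma = \{g \in \Gamma : gU^+_{2\epsilon} \subset U^+_\epsilon, \ \ g^{-1}U^-_{2\epsilon} \subset U^-_\epsilon, \ \ a(g) \geq 4, \ \ b(g) \geq 4\}.
\]
All large powers of \(g_0\) lie in \(\Sigma\).

\begin{lemma}
\label{semigroup}
Suppose that \(g,h \in \Sigma\).
\begin{enumerate}
\item If \(u \in U^+_\epsilon\), then \(\frac12a(g)\ell_+(u) \leq \ell_+(gu) \leq 2a(g)\ell_+(u)\).
\item The product \(gh\) lies in \(\Sigma\), and both \(\frac{a(gh)}{a(g)a(h)}\) and \(\frac{b(gh)}{b(g)b(h)}\) lie in \([\frac12,2]\).
\item The element \(g\) is admissible, and both \(\frac{\lambda(g)}{a(g)}\) and \(\frac{\mu(g)}{b(g)}\) lie in \([\frac12,2]\).
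\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume that \(\ell_+(u) = 1\). Then \(u - \frac12\Delta_+\) and \(2\Delta_+ - u\) belong to \(U^+_{2\epsilon}\), where \(\ell_+ \circ g\) is nonnegative. The same argument applies to \(g^{-1}\), \(\ell_-\) and \(b(g)\). Part (2) follows by applying these estimates to \(g\) acting on \(h\Delta_+\), and to \(h^{-1}\) acting on \(g^{-1}\Delta_-\).

Since \(g\) maps \(U^+_{2\epsilon} \setminus \{0\}\) into the interior of \(U^+_{2\epsilon}\), the Perron--Frobenius theorem shows that \(g\) is proximal, with a leading eigenvector in \(U^+_\epsilon\). Part (1) estimates its eigenvalue, which is at least \(2\). The same goes for \(g^{-1}\), and the sum of the two normalized eigenvectors is big by \eqref{bigsum}.
\end{proof}

Let \(G\) be the identity component of the Zariski closure of \(\Gamma\). The subgroup \(\Gamma \cap G\) has finite index in \(\Gamma\), so it is irreducible, and it is Zariski dense in \(G\). For \(g \in \Sigma\), put
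\[
\theta(g) = n \cdot \frac{\log b(g)}{\log (a(g)b(g))}.
\]
The next lemma, which follows the method of~\cite{ams}, shows that nothing is lost in passing from \(\Gamma\) to \(\Sigma\).

\begin{lemma}
\label{interval}
The following hold.
\begin{enumerate}
\item If \(\gamma_j \in \Gamma\) and \(\norm{\gamma_j} \to \infty\), then after passing to a subsequence there are \(g_j \in \Sigma\) with \(a(g_j) \asymp \norm{\gamma_j}\) and \(b(g_j) \asymp \norm{\gamma_j^{-1}}\).
\item \(J(\Gamma)\) is the set of limits of sequences \(\theta(g_j)\) with \(g_j \in \Sigma\) and \(a(g_j)b(g_j) \to \infty\).
\item \(J(\Gamma)\) is a closed interval centered at \(n/2\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As the determinants are \(\pm1\), we also have \(\norm{\gamma_j^{-1}} \to \infty\). Pass to a subsequence for which \(\gamma_j/\norm{\gamma_j} \to S\) and \(\gamma_j^{-1}/\norm{\gamma_j^{-1}} \to S'\). These limits are nonzero, and they map the pseudoeffective cone into itself. By irreducibility, neither of the functions
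\[
c_+(h,h') = \ell_+(hSh'\Delta_+), \qquad c_-(h,h') = \ell_-(h'^{-1}S'h^{-1}\Delta_-)
\]
vanishes identically on the irreducible variety \(G \times G\). We can therefore choose \(h,h' \in \Gamma \cap G\) at which both are nonzero, and hence positive.

As \(M \to \infty\), the maps \(\lambda(g_0)^{-2M}g_0^MhSh'g_0^M\) converge to \(v \mapsto c_+\ell_+(v)\Delta_+\). The property of mapping \(U^+_{2\epsilon} \setminus \{0\}\) into the interior of \(U^+_\epsilon\) is open and is unaffected by positive scaling, so it holds for \(g_0^MhSh'g_0^M\) when \(M\) is large. The corresponding property of \(g_0^{-M}h'^{-1}S'h^{-1}g_0^{-M}\) holds for the same reason. Fix such an \(M\), and set \(g_j = g_0^Mh\gamma_jh'g_0^M\). By openness again, \(g_j\) satisfies both cone conditions for large \(j\). The ratios \(a(g_j)/\norm{\gamma_j}\) and \(b(g_j)/\norm{\gamma_j^{-1}}\) have positive limits, which proves the claim.

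(2) The set of such limits is closed, and it is contained in \(J(\Gamma)\) by Lemma~\ref{semigroup}, (3). It contains \(\kappa(g)\) whenever \(\lambda(g) > 1\), as we see by applying (1) to \(\gamma_j = g^j\).

(3) Suppose that \(g,h \in \Sigma\), and that \(\log(a(g)b(g))\) and \(\log(a(h)b(h))\) are both at least \(R\). By Lemma~\ref{semigroup}, (2), the number \(\theta(g^ph^q)\) is within \(O(1/R)\) of the average of \(\theta(g)\) and \(\theta(h)\) with weights \(p\log(a(g)b(g))\) and \(q\log(a(h)b(h))\). These averages are dense between \(\theta(g)\) and \(\theta(h)\). Letting \(R \to \infty\) and using (2), we find that \(J(\Gamma)\) is convex. It is symmetric because \(\kappa(g^{-1}) = n - \kappa(g)\).
\end{proof}

We can now attach a divisor to each infinite word in \(\Sigma\).

\begin{lemma}
\label{word}
Let \(g_1,g_2,\ldots\) be elements of \(\Sigma\). Put
\[
w_k = g_1\cdots g_k, \qquad a_k = a(w_k), \qquad b_k = b(w_k), \qquad m_k = a_kb_k.
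\]
Let \(\Delta\) be a limit point of the pseudoeffective classes \(w_k\Delta_+/a_k\), let \(D\) be an \(\R\)-divisor representing \(\Delta\), and let \(A\) be sufficiently ample. Then, for all large \(k\),
\begin{align*}
h^0(X,\floor{mD}+A) &\geq c\,b_k^n \quad \text{if } m \geq m_k, \\
h^0(X,\floor{mD}+A) &\leq C\,b_k^n \quad \text{if } 1 \leq m \leq m_k,
\end{align*}
with \(c\) and \(C\) independent of \(k\) and \(m\). The same bounds hold for \(\vol(mD+A)\).
\end{lemma}

\begin{proof}
The classes \(w_k\Delta_+/a_k\) lie in the compact set \(U^+_\epsilon \cap \{\ell_+ = 1\}\), so \(\Delta\) exists and lies there too. By \eqref{bigsum}, \(\Delta + \Delta_-\) is big, and hence comparable to \(A\). Together with \eqref{rounding}, this gives
\begin{equation}
\label{sandwich}
\floor{mD}+A \asymp mD + A \asymp m\Delta + \Delta_- \qquad (m \geq 1).
\end{equation}

The class \(w_k^{-1}\Delta\) is a limit of classes \(g_{k+1}\cdots g_j\Delta_+/a_j\), so it belongs to \(U^+_\epsilon\). Applying Lemma~\ref{semigroup}, (1) to \(w_k\) shows that \(\ell_+(w_k^{-1}\Delta) = \xi_k/a_k\) with \(\frac12 \leq \xi_k \leq 2\). We may therefore write
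\[
w_k^{-1}(m\Delta + \Delta_-) = b_k\left(\xi_k\frac{m}{m_k}u^+ + u^-\right),
\]
where the classes \(u^\pm \in U^\pm_\epsilon\) are pseudoeffective and \(\ell_\pm(u^\pm) = 1\). By \eqref{bigsum}, the right side is at least \(c\,b_kH\) when \(m \geq m_k\), and at most \(C\,b_kH\) when \(m \leq m_k\).

Since \(w_k^{-1}\) preserves the order, \eqref{sandwich} yields bounds of the same form for \(w_k^{-1}(\floor{mD}+A)\) and \(w_k^{-1}(mD+A)\). Now \(w_k^{-1}\) is induced by a pseudoautomorphism, which preserves \(h^0\) and the volume, and \(b_k \geq 2^k\) tends to infinity. The claims follow from Lemma~\ref{sections} and the monotonicity of the volume.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}, (1)]
By Lemma~\ref{interval}, there are \(h_j \in \Sigma\) with \(\theta(h_j) \to \kappa\) and \(a(h_j)b(h_j) \to \infty\). Form the word in which \(h_1\) is repeated \(N_1\) times, then \(h_2\) is repeated \(N_2\) times, and so on, where \(N_j \geq j\log(a(h_{j+1})b(h_{j+1}))\). Lemma~\ref{semigroup}, (2) gives
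\[
\frac{n\log(b_{k+1}/b_k)}{\log(m_{k+1}/m_k)} \to \kappa, \qquad \text{and hence} \qquad \frac{n\log b_k}{\log m_k} \to \kappa.
\]
Because \(\log m_k \geq k\), the choice of the \(N_j\) ensures that \(\log m_{k+1}/\log m_k \to 1\). For \(m_k \leq m \leq m_{k+1}\), Lemma~\ref{word} places \(h^0(X,\floor{mD}+A)\) between \(c\,b_k^n\) and \(C\,b_{k+1}^n\). So \(D\) has growth exponent \(\kappa\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}, (2)]
After changing \(f\) on a bounded interval, we may assume that \(\kappa' \leq mf'(m)/f(m) \leq \kappa''\) for all \(m \geq 1\), where \(\kappa'\) and \(\kappa''\) are interior points of \(J(\Gamma)\). Lemma~\ref{interval}, (2) supplies \(g',g'' \in \Sigma\) with
\[
n\log(2b(g')) \leq \kappa'\log\frac{a(g')b(g')}{4}, \qquad n\log\frac{b(g'')}{2} \geq \kappa''\log(4a(g'')b(g'')).
\]
We build a word one letter at a time, starting from \(g_1 = g'\) and keeping track of the error
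\[
E_k = n\log b_k - \log f(m_k).
\]
Take \(g_{k+1} = g'\) if \(E_k \geq 0\), and \(g_{k+1} = g''\) otherwise. By Lemma~\ref{semigroup}, (2), we have \(E_{k+1} \leq E_k\) in the first case and \(E_{k+1} \geq E_k\) in the second. Since only two letters are used, \(m_{k+1}/m_k\) and \(\abs{E_{k+1} - E_k}\) are bounded. It follows that \(E_k\) is bounded, so that \(b_k^n \asymp b_{k+1}^n \asymp f(m)\) for \(m_k \leq m \leq m_{k+1}\). Now apply Lemma~\ref{word}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}, (3)]
Replacing \(g_0\) by a power, we may assume that \(g_0 \in G\). The endomorphisms of \(N^1(X)\) commuting with \(G\) form a division algebra which acts on the line \(\R\Delta_+\), so they are real scalars. Hence \(V = N^1(X) \otimes \C\) is an irreducible representation of \(G\). Thus \(G\) is reductive with scalar center. As the determinant is \(1\) on \(G\), the center is finite and \(G\) is semisimple.

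A subgroup of finite index in \(\Gamma\) preserves a nonzero bilinear form exactly when \(V\) is isomorphic to its dual as a representation of \(G\). In that case \(\lambda = \mu\) on \(\Gamma \cap G\), hence on \(\Gamma\), and \(J(\Gamma) = \{n/2\}\). Assume from now on that \(V\) is not self-dual.

We claim that any subsemigroup \(\Sigma' \subset \Sigma \cap G\) which is Zariski dense in \(G\) contains an element \(g\) with \(\kappa(g)\) transcendental. Choose \(g \in \Sigma'\) by Theorem~\ref{prasadrapinchuk}, and let \(\mathbb T\) be the maximal torus in which it generates a dense subgroup. Since \(g\) and \(g^{-1}\) are proximal, the linear function \(\chi \mapsto \log\abs{\chi(g)}\) has a unique maximizer \(\chi_+\) and a unique minimizer \(\chi_-\) among the weights of \(\mathbb T\) on \(V\). They satisfy \(\chi_+(g) = \lambda(g)\) and \(\chi_-(g) = \mu(g)^{-1}\). Both are vertices of the weight polytope, so they lie in the Weyl orbit of the highest weight and have the same length. If \(\kappa(g)\) were rational, then \(\lambda(g)^p = \mu(g)^q\) for some positive integers \(p\) and \(q\). The character \(p\chi_+ + q\chi_-\) would then be trivial on \(g\), and so on \(\mathbb T\). Comparing lengths gives \(\chi_+ = -\chi_-\). But then \(V\) and its dual share an extremal weight and are isomorphic. This proves the claim.

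Recall that the Zariski closure of a subsemigroup of \(G\) is a subgroup. Suppose that \(h \in \Gamma \cap G\) has \(a(h) \neq 0\) and \(b(h) \neq 0\). As in the proof of Lemma~\ref{interval}, both \(g_0^M\) and \(g_0^Mhg_0^M\) lie in \(\Sigma \cap G\) for large \(M\), so \(h\) lies in the closure of \(\Sigma \cap G\). Such elements \(h\) are dense in \(G\), and therefore \(\Sigma \cap G\) is dense. By the claim, \(J(\Gamma) \neq \{n/2\}\).

Finally, let \(\kappa' < \kappa''\) be interior points of \(J(\Gamma)\), and put \(p = \kappa'/(n-\kappa')\) and \(q = \kappa''/(n-\kappa'')\). Consider the following conditions on \(g \in \Sigma\):
\[
(2a(g))^p < b(g)/2, \qquad 2b(g) < (a(g)/2)^q.
\]
By Lemma~\ref{semigroup}, they are preserved under products and imply \(\kappa' < \kappa(g) < \kappa''\). By Lemma~\ref{interval}, (2), some \(g\) satisfies them, and after taking a power we may assume that \(g \in G\). Let \(\Sigma'\) be the semigroup of all elements of \(\Sigma \cap G\) satisfying them. Given \(h \in \Sigma \cap G\), strictness of the inequalities shows that \(g^Nh \in \Sigma'\) for large \(N\). Hence \(\Sigma'\) is Zariski dense, and the claim gives an admissible element whose value of \(\kappa\) is a transcendental number in \((\kappa',\kappa'')\).
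\end{proof}

We return to the manifolds \(X_n\).

\begin{proof}[Proof of Theorems~\ref{threefold} and \ref{everyreal}]
By Theorem~\ref{computation}, (1), the results above apply to \(\Gamma_n\), with \(g_0 = \phi^\ast\). In Lemma~\ref{word}, take every letter to be the same large power \(g_0^M\). Then \(\Delta = \Delta_+\), \(b_k = \mu(g_0)^{Mk}\) and \(m_k = (\lambda(g_0)\mu(g_0))^{Mk}\), so that \(h^0(X,\floor{mD}+A) \asymp m^{\kappa_n}\). With Theorem~\ref{computation}, (2), the case \(n = 3\) proves Theorem~\ref{threefold}, (1).

The interval \(J(\Gamma_n)\) contains \([\kappa_n,n-\kappa_n]\). Its interior thus contains \([6/5,9/5]\) when \(n = 3\), and \([n/3,2n/3]\) when \(n \geq 4\). These intervals cover \([6/5,\infty)\), so the remaining assertions follow from Theorem~\ref{general}, (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{computation}, (3)]
Write \(X = X_3\) and \(\Gamma = \Gamma_3\). Numerically trivial divisors have growth exponent \(0\), big divisors have exponent \(3\), and every point of \(J(\Gamma)\) occurs by Theorem~\ref{general}. Let \(D\) be a pseudoeffective \(\R\)-divisor which is neither big nor numerically trivial.

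Suppose first that \(D \equiv x\,gH_i\) with \(x > 0\) and \(g \in \Gamma\). For \(A\) sufficiently ample and a suitable fixed \(e\), applying \(g^{-1}\) and Lemma~\ref{sections} gives
\[
h^0(X,\floor{xm/2}H_i) \leq h^0(X,\floor{mD}+A) \leq h^0(X,\lceil xm \rceil H_i + eH).
\]
The left side is at least \(cm^2\), since the \(i\)th projection maps \(X\) onto \(\P^2\). The right side is at most \(Cm^2\) by Kodaira vanishing and Riemann--Roch, since \(H_i^3 = 0\). So the exponent is \(2\). It remains to show that for every other \(D\), the exponent lies in \(J(\Gamma)\) if it exists.

\emph{Step 1: every big class has a translate in the cone \(\mathcal C\) spanned by \(H_1,H_2,H_3\).} The intersection numbers on \(X\) are
\[
H_i^3 = 0, \qquad H_i^2H_{i+1} = 2, \qquad H_i^2H_{i-1} = 4, \qquad H_1H_2H_3 = 9.
\]
The form \(\delta = x_1+x_2+x_3\) is a positive multiple of intersection with \((H_1+H_2+H_3)^2\), so it is positive on nonzero pseudoeffective classes. Moreover \(\delta(R_i\beta) = \delta(\beta) + 3x_i(\beta)\). Starting from a rational big class \(\beta\), apply \(R_i\) whenever \(x_i < 0\). The values of \(\delta\) decrease in a discrete set of positive numbers, so we reach \(g\beta \in \mathcal C\) with \(\delta(g\beta) \leq \delta(\beta)\). By \eqref{normbig}, only finitely many \(g\) arise as \(\beta\) ranges over a compact subset of \(\Bigc(X)\). The claim for real classes follows by taking limits.

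Let \(\mathcal C_0\) be the cone spanned by the three big classes \(H_i + H_{i+1}\). A big class in \(\mathcal C\) lies either in \(\mathcal C_0\) or in one of the sets
\[
\mathcal C_i = \{\beta \in \mathcal C : x_i > x_{i+1} + x_{i-1} > 0\}, \qquad i = 1,2,3.
\]

\emph{Step 2: there are arbitrarily large \(t\) with \(tD + A \in \Gamma\mathcal C_0\).} Let \(\Lambda\) be the group generated by \(R_2\) and \(R_3\). It fixes \(H_1\) and the linear form \(\ell(\beta) = \beta \cdot H_1^2 = 2x_2+4x_3\). For \(\beta \in \mathcal C_1\),
\begin{equation}
\label{cusp}
\vol(\beta) = \beta^3 \geq x_1(\beta)^2\,\ell(\beta) \geq \ell(\beta)^3/16.
\end{equation}
The set \(\mathcal B = \Lambda\mathcal C_1\) is open, because \(\mathcal C_1 \cup R_2\mathcal C_1 \cup R_3\mathcal C_1\) is a neighborhood of \(\mathcal C_1\). Its boundary in \(\Bigc(X)\) is contained in \(\Lambda\mathcal C_0\). Indeed, suppose that \(g_j\beta_j\) converges to a big class \(\beta\), with \(g_j \in \Lambda\) and \(\beta_j \in \mathcal C_1\). Then \(\ell(\beta_j) \to \ell(\beta) > 0\) and \(\vol(\beta_j) \to \vol(\beta)\), so the \(\beta_j\) are bounded by \eqref{cusp}. By \eqref{normbig} there are only finitely many \(g_j\), and so \(\beta \in \mathcal B \cup \Lambda\mathcal C_0\).

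Assume that \(tD+A\) avoids \(\Gamma\mathcal C_0\) for all large \(t\). By Step 1, the cyclic symmetry and connectedness, we may suppose that \(g(tD+A) \in \mathcal B\) for a single \(g \in \Gamma\) and all large \(t\). As \(D\) is not big, \eqref{cusp} forces \(\ell(gD) = 0\). Thus \(gD \equiv xH_1 + y\alpha_2\) for some \(x\) and \(y\). One computes \(R_2R_3\alpha_2 = \alpha_2 - 9H_1\), so that \((R_2R_3)^kgD \equiv gD - 9kyH_1\). This is pseudoeffective for every \(k \in \Z\), which requires \(y = 0\). But then \(gD \equiv xH_1\), the case which we have excluded.

\emph{Step 3: the exponent lies in \(J(\Gamma)\).} By Step 2, there are integers \(m_j \to \infty\), elements \(\gamma_j \in \Gamma\) and numbers \(t_j > 0\) such that
\[
m_jD + A \asymp t_j\,\gamma_jH.
\]
Taking norms gives \(m_j \asymp t_j\norm{\gamma_j}\). Since \(\gamma_j^{-1}A \leq Ct_jH\), we also have \(\norm{\gamma_j^{-1}} \leq Ct_j\). For the opposite bound, choose a nonzero linear form \(\eta\) which is nonnegative on the pseudoeffective cone and vanishes on \(D\). Then \(t_j\,\eta(\gamma_jH) \leq C\). On the other hand, \(H \leq C\norm{\gamma_j^{-1}}\gamma_jH\) gives \(\norm{\gamma_j^{-1}}\,\eta(\gamma_jH) \geq c\). Altogether,
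\[
t_j \asymp \norm{\gamma_j^{-1}}, \qquad m_j \asymp \norm{\gamma_j}\,\norm{\gamma_j^{-1}}.
\]
In particular both norms tend to infinity, and Lemma~\ref{sections} shows that \(h^0(X,\floor{m_jD}+A) \asymp \norm{\gamma_j^{-1}}^3\). If \(D\) has a growth exponent, it must equal
\[
\lim_{j \to \infty}\frac{3\log\norm{\gamma_j^{-1}}}{\log(\norm{\gamma_j}\,\norm{\gamma_j^{-1}})},
\]
and this lies in \(J(\Gamma)\) by Lemma~\ref{interval}.
\end{proof}

\begin{remark}
Nakayama's \(\kappa_\sigma(D)\) is defined in the same way as \(\kappa_\sigma^\R(D)\), but with \(k\) restricted to the integers. Choi and Park~\cite{choipark} leave open whether \(\kappa_\sigma(D) = \floor{\kappa_\sigma^\R(D)}\) always holds. Applying Theorem~\ref{general}, (2) on \(X_4\) with \(f(m) = m^2/\log m\) gives a divisor with \(\kappa_\sigma^\R(D) = 2\) and \(\kappa_\sigma(D) = 1\).
\end{remark}

\begin{remark}
On \(X_n\) these growth rates can be read from the shape of the pseudoeffective cone. The maps \(w_k\) preserve Lebesgue measure on \(N^1(X_n)\), and the Picard rank equals the dimension. So for the divisors of Theorem~\ref{general}, (2), the proof of Lemma~\ref{word} shows that \(h^0(X_n,\floor{mD}+A)\) is comparable to the measure of \(\{\beta : 0 \leq \beta \leq mD+A\}\). Invariant convex cones for reflection groups which preserve no quadratic form go back to Kac and Vinberg~\cite{kacvinberg}, and the relation between ratios of logarithms of eigenvalues and the regularity of the boundary of such cones is studied by Benoist~\cite{benoistdivisibles}.
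\end{remark}

\begin{remark}
We do not know whether \(J(\Gamma_3)\) is exactly \([\kappa_3,3-\kappa_3]\). We also do not know whether the numbers strictly between \(1\) and \(\kappa_3\) occur as growth exponents on Calabi--Yau manifolds. This is the only range left undecided. The value \(1\) occurs for the fiber class of an elliptic K3 surface, every value \(\kappa \geq \kappa_3\) occurs by the proof of Theorem~\ref{everyreal}, and no exponent lies strictly between \(0\) and \(1\) by a theorem of Nakayama~\cite[Theorem V.1.12]{nakayama}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ams}
Herbert Abels, Gregory Margulis, and Gregory Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. \textbf{91} (1995), 1--30.

\bibitem{benoist}
Yves Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. \textbf{7} (1997), no.~1, 1--47.

\bibitem{benoistdivisibles}
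Yves Benoist, \emph{Convexes divisibles. {I}}, Algebraic groups and arithmetic, Tata Inst. Fund. Res., Mumbai, 2004, pp.~339--374.

\bibitem{bclr}
Callum Brodie, Andrei Constantin, Andre Lukas, and Fabian Ruehle, \emph{Flops for complete intersection {C}alabi--{Y}au threefolds}, J. Geom. Phys. \textbf{186} (2023).

\bibitem{cantatoguiso}
Serge Cantat and Keiji Oguiso, \emph{Birational automorphism groups and the movable cone theorem for {C}alabi--{Y}au manifolds of {W}ehler type via universal {C}oxeter groups}, Amer. J. Math. \textbf{137} (2015), no.~4, 1013--1044.

\bibitem{choipark}
Sung Rak Choi and Jinhyung Park, \emph{Comparing numerical {I}itaka dimensions again}, arXiv:2111.00934.

\bibitem{flt}
Simion Filip, John Lesieutre, and Valentino Tosatti, \emph{The volume of a divisor and cusp excursions of geodesics in hyperbolic manifolds}, arXiv:2312.01012.

\bibitem{hoffstenger}
Michael Hoff and Isabel Stenger, \emph{On the numerical dimension of {C}alabi--{Y}au 3-folds of {P}icard number 2}, arXiv:2111.13521.

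\bibitem{jiangwang}
Chen Jiang and Long Wang, \emph{On numerical dimensions of {C}alabi--{Y}au varieties}, Int. Math. Res. Not. IMRN (2024).

\bibitem{kacvinberg}
Victor Kac and \`Ernest Vinberg, \emph{Quasi-homogeneous cones}, Mat. Zametki \textbf{1} (1967), 347--354.

\bibitem{lazarsfeld}
Robert Lazarsfeld, \emph{Positivity in algebraic geometry. {II}}, Springer-Verlag, Berlin, 2004.

\bibitem{lesieutre}
John Lesieutre, \emph{Notions of numerical {I}itaka dimension do not coincide}, J. Algebraic Geom. \textbf{31} (2022), arXiv:1904.10832.

\bibitem{nakayama}
Noboru Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs, vol.~14, Mathematical Society of Japan, Tokyo, 2004.

\bibitem{oguiso}
Keiji Oguiso, \emph{Automorphism groups of {C}alabi--{Y}au manifolds of {P}icard number 2}, J. Algebraic Geom. \textbf{23} (2014), no.~4, 775--795.

\bibitem{pr}
Gopal Prasad and Andrei Rapinchuk, \emph{Existence of irreducible {$\mathbb R$}-regular elements in {Z}ariski-dense subgroups}, Math. Res. Lett. \textbf{10} (2003), no.~1, 21--32.

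\bibitem{yanez}
Jos\'e Ignacio Y\'a\~nez, \emph{Birational automorphism groups and the movable cone theorem for {C}alabi--{Y}au complete intersections of products of projective spaces}, arXiv:2103.11638.

\end{thebibliography}

\end{document}
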